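# Infinitely many mobility edges in a spin-orbit coupled quasicrystal with power-law hopping

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical work on the Aubry-André-Harper chain with hopping $1/r^a$ and Rashba spin-orbit coupling has found a few mobility edges for $a>1$, and a single edge in certain windows of the potential strength $W$. We prove that the infinite chain has infinitely many mobility edges for every $1<a<2$, every nonzero Rashba coupling and all sufficiently large $W$. We construct localized states that account for all but a small fraction of the lattice sites. Each of their energies is approached from both sides by gap edges, immediately above which there is absolutely continuous spectrum. The spin-orbit coupling creates these extended states by moving a node of the band-edge wave function away from the cusp of the dispersion relation.

## I. Introduction

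Random potentials localize quantum particles [1], and quasiperiodic potentials can do the same. In the Aubry-André-Harper (AAH) chain all states localize at one value of the potential strength $W$, so there is no mobility edge [2].

Hopping of the form $1/r^a$ changes this. For $a>1$, Deng *et al.* [3] found numerically that low-lying extended states are separated from localized ones by a mobility edge. For $a<2$ they saw the extended states persist to very large $W$. Monthus [4] argued perturbatively that localized states exist for $a>1$. In a related self-dual model, Gopalakrishnan [5] observed extended and localized sub-bands side by side.

Sahu and Datta [6] added Rashba spin-orbit (RSO) coupling. On finite chains with $a=1.5$ they found a few additional extended bands, with edges at level fractions of the form $\beta^s\pm\beta^m$, where $\beta$ is the inverse golden ratio. In windows of larger $W$ only one edge remained.

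The rigorous localization theorems for this type of model need much faster decay of the hopping [7,8], or a monotone potential in place of the cosine [9]. Coexistence of extended and localized states is known for specially designed analytic potentials [10]. Avila [11] showed that a typical analytic potential with nearest-neighbor hopping has finitely many transitions, and he gave examples with any finite number.

In this article we prove that the chain of Ref. [6] has infinitely many mobility edges, and that its extended states accumulate at most of the localized energies. In momentum space the hopping becomes a potential with an attractive cusp. This cusp binds states at the upper edge of a gap if the band-edge wave does not vanish there. Without RSO coupling the wave is odd and does vanish, whereas RSO coupling displaces its node. States bound in momentum space are extended in real space.

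We use several known methods: the KAM iteration for transfer matrices [12,13], elimination of non-resonant modes by a fixed point [14], the passage from reducibility to localization [15], and multiscale analysis with two resonant phases [16]. The new ingredients are the calculation of the displaced node and an inequality obtained by averaging over the phase.

Section II states the model and the theorem. Section III constructs the localized states and computes the effect of RSO coupling at a gap. Section IV constructs the extended states, and Sec. V concludes. One iteration step is proved in the Appendix.

## II. Generalized Aubry-André Hamiltonian with RSO coupling

The Hamiltonian of Ref. [6] acts on spinors by

$$
(H\Psi)_n=-t\sum_{r\ne0}\frac{\Psi_{n+r}}{|r|^a}+it(\alpha_y\sigma_z-\alpha_z\sigma_y)(\Psi_{n-1}-\Psi_{n+1})+W\cos2\pi(n\beta+\phi)\,\Psi_n .
$$

The spin matrix has eigenvalues $\pm\lambda$, where $\lambda=(\alpha_y^2+\alpha_z^2)^{1/2}$. Hence $H$ splits into two complex conjugate scalar chains. We keep one of them, measure energy in units of $W/2$, and put $g=2t/W$:

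$$
(H_\phi\psi)_n=\sum_r\hat v(r)\psi_{n+r}+2\cos2\pi(n\beta+\phi)\psi_n,\qquad
v(x)=-2g\sum_{r\ge1}\frac{\cos2\pi rx}{r^a}+2g\lambda\sin2\pi x .
$$

For $1<a<2$, the function $v$ is smooth on $\mathbb T=\mathbb R/\mathbb Z$ except at $0$. There it equals $gc_a|x|^{a-1}$ plus a smooth function, with $c_a>0$ [17].

Let $\|x\|$ be the distance to $\mathbb Z$. We assume $\|n\beta\|\ge c/|n|$ for $n\neq0$, which includes $\beta=(\sqrt5-1)/2$. Successive visits of an orbit $x_m=x+m\beta$ to an interval of length $\delta$ are then between $c/\delta$ and $C/\delta$ steps apart.

With $\psi_n=\int\hat\psi(x)e^{2\pi inx}dx$, the operator $H_\phi$ becomes

$$
\hat\psi\mapsto e^{-2\pi i\phi}\hat\psi(x+\beta)+e^{2\pi i\phi}\hat\psi(x-\beta)+v(x)\hat\psi(x). \tag{1}
$$

Its Aubry dual is the chain $(\mathcal H_xu)_m=u_{m+1}+u_{m-1}+v(x_m)u_m$.

We use the following standard facts [2,18]. The two chains have the same integrated density of states $\mathcal N(E)$. It is continuous, and it equals $1-2\rho$, where $\rho$ is the rotation number of the dual transfer matrices. In gaps it takes values in $\mathbb Z+\beta\mathbb Z$.

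Put $\epsilon=(a-1)^2/100$ and $\tau=1+\epsilon/8$. For $\gamma>0$ define

$$
\mathcal D=\{\rho\in(0,\tfrac12):\ |\cos2\pi\rho|\ge\gamma,\ \ \|2\rho+n\beta\|\ge\gamma(1+|n|)^{-\tau}\ \text{for all }n\}.
$$

This set has measure $\frac12-O(\gamma)$. For $\rho\in\mathcal D$ the number $1-2\rho$ is not a gap label, so a unique energy $E(\rho)$ has $\mathcal N=1-2\rho$.

**Theorem.** *Let $1<a<2$, $\lambda>0$ and $\gamma>0$. For all sufficiently small $g>0$ and every $\rho\in\mathcal D$, the following hold.*

*(i) If $\phi+n\beta=\pm\rho$ mod 1, then $E(\rho)$ is an eigenvalue of $H_\phi$. Its eigenvector is $\delta_n+O(g)$ in $\ell^1$.*

*(ii) $E(\rho)$ is a limit, from either side, of upper gap edges $E_k$ with $\mathcal N(E_k)=1-2\{k\beta\}$. Above each $E_k$ there is a set $\mathcal G_k$ of energies, of right Lebesgue density one at $E_k$, that carry quasiperiodic Bloch waves. For every $\phi$, $H_\phi$ has absolutely continuous spectrum on every subset of $\mathcal G_k$ of positive measure.*

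By the ergodic theorem, for almost every $\phi$ part (i) gives linearly independent localized states on a fraction $1-O(\gamma)$ of the sites. They have infinitely many distinct energies. By (ii), there is absolutely continuous spectrum between any two of these energies.

**Corollary.** *For $W$ large and almost every $\phi$, the energy axis cannot be divided into finitely many intervals, each free of either eigenvalues or absolutely continuous spectrum.*

This is the sense in which there are infinitely many mobility edges.

## III. Renormalization of the dual chain

We introduce the cusp one scale at a time. Let $K_1$ be large and put

$$K_{j+1}=K_j^{1+\epsilon},\qquad h_j=1/K_j,\qquad N_j=K_{j+1}^{\tau}.$$

Fix a smooth nonincreasing function $\chi$ that equals $1$ on $[0,\frac18]$ and $0$ on $[\frac14,\infty)$. Define

$$
\varphi_h(x)=gc_a(a-1)\int_{|x|}^\infty y^{a-2}\chi(y/h)\,dy,\qquad V_0=0,\qquad V_j=v+\varphi_{h_j}.
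$$

Each $V_j$ is smooth, and $V_j\to v$ uniformly. For $j\ge1$, the difference $V_j-V_{j+1}$ is even and supported in $|x|\le h_j$. Its $i$th derivative is $O(gh_j^{a-1}K_{j+1}^i)$.

In the variables $(u_m,\frac12(u_{m+1}-u_{m-1}))$, the transfer matrix for a potential $V$ is

$$
T_V(x)=e^{-V(x+\beta)\Pi/2}\begin{pmatrix}E/2&1\\E^2/4-1&E/2\end{pmatrix}e^{-V(x)\Pi/2},\qquad \Pi=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
$$

Let $\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$ and $R(\rho)=e^{2\pi\rho\Omega}$. If $E=2\cos2\pi\rho_0$, then $T_0$ is conjugated to $R(\rho_0)$ by $B_0=\mathrm{diag}(z_0,z_0^{-1})$, where $z_0=(\sin2\pi\rho_0)^{-1/2}$.

With $p=\lceil500/\epsilon\rceil$, we use the norms

$$
|F|_K=\sup_n(1+|n|/K)^p|\hat F(n)|,\qquad \|Y\|_K=\sum_n(1+|n|/K)^p|\hat Y(n)|,
$$

$$
[f]_j=\sum_{i=0}^pK_j^{-i}\sup_{|x|\le h_j}|f^{(i)}(x)| .
$$

The last one decreases with $j$. If $f(0)=0$, then $[f]_{j+1}\le2(K_j/K_{j+1})[f]_j$.

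At level $j$ we seek $B_j:\mathbb T\to SL(2,\mathbb R)$ and a constant matrix $A_j$ with

$$
B_j(x+\beta)^{-1}T_{V_j}(x)B_j(x)=A_j+\mathcal R_j(x),\qquad |\mathcal R_j|_{K_{j+1}}\le gK_j^{-50}. \tag{2}
$$

Here $\mathcal R_0=0$. Write the first row of $B_j$ as $\ell_j=(\tilde w_j,w_j)$, and put $z_j=\tilde w_j+iw_j$. In this frame $T_{V_{j+1}}$ becomes

$$
e^{F(x+\beta)/2}(A_j+\mathcal R_j)e^{F(x)/2},\qquad F=(V_j-V_{j+1})\begin{pmatrix}-\tilde w_jw_j&-w_j^2\\ \tilde w_j^2&\tilde w_jw_j\end{pmatrix}. \tag{3}
$$

We must also track the breaking of reflection symmetry. With $S=\mathrm{diag}(1,-1)$, define

$$\ell^*(x)=\ell(-x)S,\qquad Y^*(x)=SY(-x)S,\qquad F^*(x)=-SF(-x)S.$$

A superscript $\pm$ denotes the part that is even or odd under $*$. Thus $\ell^-=(\tilde w^{\rm odd},w^{\rm even})$, and $z^*(x)=\overline{z(-x)}$. Integration by parts gives, for $j\ge1$,

$$
|F|_{K_{j+1}}\lesssim gK_j^{-a}[\ell_j]_j^2,\qquad |F^-|_{K_{j+1}}\lesssim gK_j^{-a}[\ell_j]_j[\ell_j^-]_j. \tag{4}
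$$

For $j=0$, the same estimate applied to $\varphi_1-\varphi_{h_1}$ gives $|F|_{K_1}\lesssim g$, uniformly in $K_1$.

**Lemma 1.** *Consider a matrix function of the form (3), with constant part $A=e^M$ and $M$ off-diagonal. Assume one of the following:*

*(a) $A=R(\rho')$ and $\|2\rho'+n\beta\|\gtrsim N_j^{-\tau}$ for $|n|\le N_j$;*

*(b) $|M|\lesssim1/K_{j+2}$.*

*In the norm at scale $K_{j+1}$, let $|F|+|\mathcal R|\le\mathfrak s$ and $|F^-|+|\mathcal R|\le\mathfrak s^-\le\mathfrak s$. Suppose that $\kappa=K_{j+2}\mathfrak s$ is small. Then conjugation by some $e^{Y}$ produces $A'+\mathcal R'$, where*

$$
\|Y\|_{K_{j+1}}\lesssim\kappa,\qquad \|Y^-\|_{K_{j+1}}\lesssim K_{j+2}\mathfrak s^-,\qquad |\mathcal R'|_{K_{j+2}}\lesssim\mathfrak sK_{j+1}^{-60},
$$

$$
|A'-A|\lesssim\mathfrak s,\qquad |A'_{11}-A'_{22}|\lesssim\mathfrak s^- .
$$

*In case (b), $\log A'=M+\hat F(0)+O((\kappa+|M|)\mathfrak s+|\mathcal R|)$. For the diagonal entries, $\mathfrak s$ may be replaced by $\mathfrak s^-$ in this error. All outputs depend continuously on the data.*

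The proof is in the Appendix. Below, a continuous function of $E$ is said to *sweep* an interval if it maps the current energy interval onto it. We repeatedly pass to smaller energy intervals.

### A. Non-resonant energies and localized states

Fix $\rho\in\mathcal D$. We first choose $K_1$ large and then $g$ small. We maintain

$$A_j=R(\rho_j),\qquad w_j(0)=0,\qquad [\ell_j]_j\lesssim1.$$

Before step $j$, restrict $E$ so that $\rho_j-\rho$ sweeps $[-\epsilon_j,\epsilon_j]$, where $\epsilon_j=\gamma N_j^{-\tau}/8$. Case (a) of Lemma 1 then applies. For $j\ge1$ we have $\mathfrak s\lesssim gK_j^{-a}$ and $\kappa\lesssim gK_j^{1-a+3\epsilon}$.

Next conjugate $A'$ to a rotation $R(\rho_{j+1})$ by a positive symmetric matrix. This matrix is $1+O(\mathfrak s)$. Its off-diagonal entry is $O(\mathfrak s^-)$, because that entry vanishes when $A'_{11}=A'_{22}$. A final constant rotation restores $w_{j+1}(0)=0$.

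Since $|\rho_{j+1}-\rho_j|\lesssim\mathfrak s\ll\epsilon_j$, the next restriction of $E$ is possible. The numbers $\kappa$ have sum $O(g)$, so the induction closes.

At an energy common to all these intervals, $B_j$ has a limit $B=B_0+O(g)$ in the norm of absolutely summable Fourier coefficients. The limit conjugates $T_v$ to $R(\rho)$, so this energy is $E(\rho)$. The first row of the conjugation identity gives

$$
e^{2\pi i\rho}z(x+\beta)+e^{-2\pi i\rho}z(x-\beta)+v(x)z(x)=Ez(x). \tag{5}
$$

By (1), $z$ and $\bar z$ are eigenfunctions for $\phi=-\rho$ and $\phi=\rho$, respectively. Translation along the lattice proves part (i).

### B. Asymmetry produced by the RSO coupling

The first step solves (5) for $V_1$, on the modes $|n|\le N_0$, up to $O(g^2)$. Therefore, for $0<|n|\le N_0$,

$$\hat z_1(n)=-z_0\hat V_1(n)/D_n+O(g^2),\qquad D_n=2\cos2\pi(\rho_0+n\beta)-2\cos2\pi\rho_0 .$$

The only non-real coefficients of $V_1$ come from the RSO term. Hence

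$$
\tilde w_1'(0)=-2\pi g\lambda z_0\,\frac{4\cos2\pi\rho_0\,(\cos2\pi\beta-1)}{D_1D_{-1}}+O(g^2).
$$

By the definition of $\mathcal D$, the main term has modulus comparable to $g$, with constants independent of $K_1$.

This slope survives the later steps. Put

$$d_j=\sum_{i=1}^pK_j^{1-i}\sup_{|x|\le h_j}|(\ell_j^-)^{(i)}|.$$

Then $d_1=O_{K_1}(g)$. Since $\ell^-_j(0)=0$, we also have $[\ell_j^-]_j\le2d_j/K_j$. Equation (4) and Lemma 1 give

$$
[\ell^-_{j+1}-\ell^-_j]_{j+1}\lesssim K_{j+2}\,(gK_j^{-a-1}d_j+gK_j^{-50}).
$$

So both $d_{j+1}-d_j$ and $|\tilde w'_{j+1}(0)-\tilde w_j'(0)|$ are bounded above by a constant times $gd_jK_j^{-(a-1)/2}+gK_j^{-40}$. The total change of the slope is $O_{K_1}(g^2)+O(gK_1^{-40})$, which is smaller than its initial value.

From now on $g$ and $K_1$ are fixed, and constants may depend on them. We have shown that, uniformly in $J$,

$$
z_J(0)\asymp1,\qquad [\ell_J]_J\lesssim1,\qquad [\ell_J^-]_J\lesssim1/K_J,\qquad |\tilde w_J'(0)|\asymp1. \tag{6}
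$$

These bounds hold on an energy interval where $\rho_J-\rho$ sweeps $[-cK_J^{-\tau^2},cK_J^{-\tau^2}]$.

### C. Opening of a gap and displacement of the node

For large $J$ choose an integer $k\asymp K_J^{1+\epsilon/2}$ with $|\{k\beta\}-\rho|\lesssim1/k$. We may prescribe the side of $\rho$ on which $\{k\beta\}$ lies. The symbol $o(1)$ now refers to $k\to\infty$.

Since $\tau^2<1+\epsilon/2$, we can restrict $E$ so that $\rho_J-\{k\beta\}$ sweeps $[-C_1K_J^{-a},C_1K_J^{-a}]$, with $C_1$ large.

Conjugate (3) by $R(kx)$. This commutes with $*$ and multiplies $z$ by $e^{2\pi ikx}$. It changes the norms at scale $K_{J+1}\gg k$ by a bounded factor. The constant part becomes $R(\rho_J-k\beta)$, so case (b) of Lemma 1 applies with

$$\mathfrak s\asymp K_J^{-a},\qquad \mathfrak s^-\asymp K_J^{-a-1}.$$

Apart from a multiple of $\Omega$, the mean of $F$ is

$$
\frac12\begin{pmatrix}-\mathrm{Im}\,\Gamma&\mathrm{Re}\,\Gamma\\ \mathrm{Re}\,\Gamma&\mathrm{Im}\,\Gamma\end{pmatrix},\qquad
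\Gamma=\int(V_J-V_{J+1})\,z_J^2\,e^{4\pi ikx}dx .
$$

For $n=2k$ and smooth $Z$, Taylor expansion of $Z$ at the cusp gives

$$
\int(V_J-V_{J+1})Ze^{2\pi inx}dx=\frac g{n^a}\Big[Z(0)+\frac{ia}{2\pi n}Z'(0)+O\Big(\frac{K_J^2}{n^2}[Z]_J\Big)\Big]+O\big(K_{J+1}^{-a}[Z]_{J+1}\big).
$$

The first term comes from $\varphi_{h_J}$, and the last error bounds the contribution of $\varphi_{h_{J+1}}$.

The part $(z_J^+)^2+(z_J^-)^2$ of $z_J^2$ produces $\mathrm{Re}\,\Gamma$, and the part $2z_J^+z_J^-$ produces $i\,\mathrm{Im}\,\Gamma$. By (6),

$$
\mathrm{Re}\,\Gamma=\frac{g\,z_J(0)^2}{(2k)^{a}}(1+o(1)),\qquad
\mathrm{Im}\,\Gamma=\frac{ag\,z_J(0)\tilde w_J'(0)}{\pi(2k)^{a+1}}(1+o(1)).
$$

The errors in Lemma 1 are $o(k^{-a})$ off the diagonal and $o(k^{-a-1})$ on it, so they do not affect these formulas. A constant rotation $z\mapsto ze^{-i\vartheta}$, with $\vartheta=\frac12(1+o(1))\arg\Gamma$, therefore gives

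$$
A_{J+1}=\exp\begin{pmatrix}0&\mu\\ \zeta&0\end{pmatrix},\qquad \mu+\zeta\asymp k^{-a},\qquad |\vartheta|\asymp1/k .
$$

The coefficient of $\Omega$ takes values of both signs that are much larger than $k^{-a}$. We may thus let $\mu/\zeta$ sweep $[-\frac12,\frac12]$, and then $\zeta\asymp k^{-a}$.

The band edge is at $\mu=0$, and the wave there is $w$. Near the cusp it is close to $w_*=-\vartheta z_J(0)$, with $|w_*|\asymp1/k$. More precisely, put $\sigma_j=1+k^{-a}K_{j+2}$. At $j=J+1$ we have

$$
\begin{aligned}
&[w_j^{\rm even}-w_*]_j=o(1/k),&&[w_j^{\rm odd}]_j\lesssim k/K_j+o(1/k),\\
&[\tilde w_j^{\rm odd}]_j\lesssim\sigma_j/k,&&[\tilde w_j]_j\lesssim1+k^{2-3a}\sigma_j .
\end{aligned}\tag{7}
$$

To see this, look just before the rotation by $\vartheta$. There $[z^-]_{J+1}\lesssim K_{J+1}^{-1}+\kappa/K_J=o(1/k)$ and $[z^+-z_J(0)]_{J+1}\lesssim k/K_{J+1}$. The rotation then gives (7).

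We continue up to the first level $J'$ with $K_{J'}\ge k^3$. The number of steps is bounded independently of $k$. We show that (7) and $\zeta\asymp k^{-a}$ persist, and that $\mu/\zeta$ can be made to sweep $[-c\sigma_j^{-2},c\sigma_j^{-2}]$.

At step $j$, rescale $\ell$ to $(\sigma_j^{-1/2}\tilde w,\sigma_j^{1/2}w)$. The entries of $M$ become $\sigma_j\mu$ and $\zeta/\sigma_j$, so case (b) applies. Since $\sigma_jk/K_j\lesssim1$, Eq. (7) bounds the rescaled $[\ell]_j$ and $[\ell^-]_j$ by constant multiples of

$$
\mathsf m=(\sigma_j^{-1}+\sigma_jk^{-2})^{1/2},\qquad \mathsf d=\sigma_j^{1/2}/k .
$$

We can take $\mathfrak s\asymp K_j^{-a}\mathsf m^2$ and $\mathfrak s^-\asymp K_j^{-a}\mathsf m\mathsf d$. The size of the perturbation relative to $\zeta/\sigma_j$ is of order

$$
\nu_j=(k/K_j)^a(1+\sigma_j^2k^{-2})\lesssim(k/K_j)^a+k^{-3(a-1)}=o(1).
$$

Here we used $k^{-a-2}K_j^{-a}K_{j+2}^2\le k^{4-4a+20\epsilon}$, which holds for $j\le J'$. Also $\kappa\lesssim\nu_j$.

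After applying Lemma 1, remove the diagonal of $\log A'$ by a shear $\begin{pmatrix}1&y\\0&1\end{pmatrix}$ with $y=O(\nu_j\mathsf d/\mathsf m)$. The rescaled off-diagonal entries change by $O(\nu_j\zeta/\sigma_j)$. This proves the claims about $\zeta$ and $\mu$, with $c$ halved at each step.

The rescaled $\ell^-$ changes by $O(\nu_j\mathsf d)$, and the rescaled $\ell$ by $O(\kappa\mathsf m+\nu_j\mathsf d)$. Undoing the scaling, the changes in the norm $[\cdot]_{j+1}$ are

$$
\begin{aligned}
&\Delta w^{\rm even}=O(\nu_j/k),&&\Delta w^{\rm odd}=O(\kappa/\sigma_j+\nu_j/k),\\
&\Delta\tilde w^{\rm odd}=O(\nu_j\sigma_j/k),&&\Delta\tilde w=O(\kappa+\nu_j\sigma_j/k).
\end{aligned}
$$

Two elementary bounds complete the step. The first is $\nu_j\sigma_j\lesssim1+k^{-3(a-1)}\sigma_j$. The second uses $\sigma_j^{-2}\le(k^a/K_j)^{2-a}$ and $a(2-a)=1-100\epsilon$:

$$
\kappa/\sigma_j\lesssim K_{j+2}K_j^{-2}k^{a(2-a)}+k^{-2}\le k/K_{j+1}+k^{-2}.
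$$

The old odd part of $w$ shrinks by $2K_j/K_{j+1}$, because it vanishes at $0$. Thus (7) holds at level $j+1$. Undoing the scaling costs at most a factor $\sigma_j$ in the remainder, so (2) holds too.

Write $K=K_{J'}$, $h=1/K$ and $V=v+\varphi_h$. Let $G$ be the Green's function of the dual chain with potential $V$.

**Lemma 2.** *There is an energy interval $I$ inside the gap of label $1-2\{k\beta\}$ of this chain, with the following properties. The decay rate $L(E)$ ranges over values from order $k^{-6}$ to order $1/K_{J'+2}$. For $x_m,x_{m'}\in[-h,h]$,*

$$
G(m,m')=P(x_m)P(x_{m'})\,e^{-|y_m-y_{m'}|},\qquad y_m=Lm-\Theta(x_m).
$$

*On $[-h,h]$ and for $i=0,1,2$,*

$$
\partial^i\log(P/P_*)=o(K^i),\qquad \partial^i\Theta=o(LK^{i+1}),\qquad P_*^2\asymp k^{-a-2}/L,
$$

*where $P_*$ is a constant.*

*Proof.* Restrict to $\mu>0$, with $L=\sqrt{\mu\zeta}$ in the stated range. Ignoring the remainder, the two exponential solutions are

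$$w_\pm(x_m)e^{\mp Lm},\qquad w_\pm=w\mp(L/\zeta)\tilde w.$$

Their Wronskian is $2L/\zeta$. For $m\le m'$ this gives $G(m,m')=(\zeta/2L)\,w_-(x_m)w_+(x_{m'})e^{-L(m'-m)}$.

By (7), $[w/w_*-1]_{J'}=o(1)$, and

$$
[L\tilde w/(\zeta w_*)]_{J'}\lesssim Lk^{a+1}+Lk^{3-3a}K_{J'+2}=o(LK).
$$

Also $LK=o(1)$. Put $P^2=\zeta w_+w_-/2L$ and $\Theta=\frac12\log(w_+/w_-)$. The stated bounds follow. Sites in the window are at least $cK$ apart, so $y_m$ is increasing along them.

It remains to include the remainder, which is $O(k^{-100})$ in $C^5$. Diagonalizing the constant matrix costs a factor $O(k^6)$. The two invariant directions are then found by contraction in $C^5$, since the linearized equation has an inverse of norm $O(1/L)$.

The two multipliers can be made constant by solving a scalar equation $f(x+\beta)-f(x)=f_1(x)$, which loses at most three derivatives. These operations change $L$, $w_\pm$ and the Wronskian by $O(k^{-60})$, in the scaled $C^2$ norm on the window. This is negligible.

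Finally, the conjugacy is homotopic to $R(kx)$, which gives the gap label. ∎

## IV. Analysis of the eigenstates above a gap

### A. The true band edge

The actual potential is $v=V-\varphi_h$. Define

$$\Lambda(E)=\sup_x\|\varphi_h^{1/2}G\varphi_h^{1/2}\|,$$

where $\varphi_h$ acts as multiplication by $\varphi_h(x_m)$. The operator inside the norm is nonnegative, and $\Lambda$ is continuous and nondecreasing on $I$.

Its nonzero rows occur at spacings of order $K$. The Schur test and a locally constant trial vector give

$$\Lambda\asymp k^{-a-2}K^{-a}L^{-2}.$$

This is $o(1)$ for $L\asymp1/K_{J'+2}$, and it is large for $L\asymp k^{-6}$. Let $E_k$ be the first energy in $I$ at which $\Lambda=1$.

By the Birman-Schwinger principle, $E_k$ is in the spectrum. Energies in $I$ below $E_k$ remain in a gap for all the potentials $V-s\varphi_h$, $0\le s\le1$. Thus $E_k$ is an upper gap edge with $\mathcal N(E_k)=1-2\{k\beta\}$. As $J\to\infty$, it tends to $E(\rho)$ from the prescribed side.

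Let $\mathcal S=\{m:\|x_m\|<h/2\}$. At $E=E_k$, the restriction $G_{\mathcal S}$ is boundedly invertible. Hence $\mathcal H_x-E_k$ is boundedly invertible on the complement of $\mathcal S$. Its Schur complement on $\mathcal S$ is the tridiagonal matrix

$$\mathcal J=G_{\mathcal S}^{-1}-\varphi_h\ge0.$$

The next lemma says that low-energy states must have weight close to the cusp.

**Lemma 3.** *There is $b<2$, depending only on $a$ and $\chi$, such that the following holds for large $k$. For all $x$, all small $\delta$, and all $u\in\ell^2(\mathcal S)$ that vanish where $\|x_m\|<\delta$,*

$$\langle u,\mathcal Ju\rangle\ge c_k\delta^b\|u\|_2^2 .$$

*Proof.* Put $\xi_m=u_m/P(x_m)$ and $f=\varphi_hP^2$. Number the sites of $\mathcal S$ in increasing order, and let $\Delta_i=y_{i+1}-y_i$. The inverse of the kernel $e^{-|y-y'|}$ has the quadratic form

$$
\mathcal E(\xi)=\frac12\sum_i\Big[\frac{(\xi_{i+1}-\xi_i)^2}{\sinh\Delta_i}+(\xi_i^2+\xi_{i+1}^2)\tanh\frac{\Delta_i}2\Big].
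$$

Thus $\langle u,\mathcal Ju\rangle=\mathcal E-\sum f(x_m)\xi_m^2$.

Now measure phases in units of $h$, and shift $x$ by $s$ with $|s|\le1/16$, keeping $\mathcal S$ fixed. Since $\Lambda=1$ is a bound for every phase,

$$\mathcal E_s\ge\sum f(x_m+s)\xi_m^2.$$

Lemma 2 gives $\Delta_i\asymp LK$. It also shows that the first two derivatives of $\log\Delta_i$ in $s$ are $o(1)$. Therefore $\frac12(\mathcal E_s+\mathcal E_{-s})\le(1+o(1)s^2)\mathcal E$.

With $\nabla_sf(x)=\frac12[f(x+s)+f(x-s)]-f(x)$, we obtain

$$
\langle u,\mathcal Ju\rangle\ge\sum\nabla_sf(x_m)\,\xi_m^2-o(1)s^2\mathcal E. \tag{8}
$$

Away from $0$, the definition of $\varphi_h$ gives $\varphi_h''\ge(2-a)|\varphi_h'|/|x|$. In our units it follows that $\varphi_h+|\varphi_h'|\lesssim\varphi_h''$, and so $f''\ge\frac12P_*^2\varphi_h''$.

For $s\le|x|$, integrate this bound over the half of $[x-s,x+s]$ that is nearer to $0$. For $s>|x|$, use Hölder continuity. The result is

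$$
\nabla_sf(x)\ge\begin{cases}c\,s^2|x|^{a-3}f(x),&0<s\le|x|,\\-C\,s^{a-1}f(x),&|x|<s\le1/16,\end{cases}
$$

where $c$ and $C$ depend only on $a$ and $\chi$.

Integrate against $s^{-1-b}ds$ over $2^{-1/(2-b)}\delta\le s\le1/16$. For $\delta\le|x|\le1/16$, the integral is at least

$$
f(x)\,|x|^{a-1-b}\Big[\frac c{2(2-b)}-\frac C{b+1-a}\Big].
$$

For $b$ close enough to $2$, this is at least $f(x)$. The same conclusion holds for $|x|>1/16$, where there is no negative part.

The weight has total mass $O(\delta^{-b})$. Hence (8) gives

$$C\delta^{-b}\langle u,\mathcal Ju\rangle\ge\sum f\xi^2-o(1)\mathcal E=(1-o(1))\mathcal E-\langle u,\mathcal Ju\rangle.$$

Since $\mathcal E\ge c_k\|u\|_2^2$, the lemma follows. ∎

### B. Construction of states localized in momentum space

We now fix a large $k$, and constants may depend on it.

Given $U\subset\mathbb T$, call $m$ a *visit* if $x_m\in U$. Call the sites between consecutive visits a *box*. For $x\in U$, let $u$ equal $1$ at site $0$, solve the eigenvalue equation in the two adjacent boxes, and vanish elsewhere.

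Then $(\mathcal H_x-E)u$ is supported on three visits. Denote its value at $0$ by $\Phi(E,x)$, and call the other two values *hoppings*. Eliminating all boxes leaves a tridiagonal matrix with these entries.

For two such functions $u$ and $u'$, symmetry of the operator gives

$$
\Phi(E,x)-\Phi(E',x')=\sum_m\big[v(x_m)-v(x'_m)-(E-E')\big]u_mu_m'+\text{boundary terms}. \tag{9}
$$

Each of the four boundary terms is a hopping times a value of $u$ or $u'$. They vanish if the boxes coincide.

**Initial scale.** Let $U_0=(-\delta,\delta)$. Take $\delta$ small and equal to the geometric mean of two successive closest-return distances of the rotation. Then the boxes adjacent to $0$ do not depend on $x$ for $|x|\ll\delta$.

For $|E-E_k|\le c\delta^b$, Lemma 3 bounds the Schur complement inside each box from below by $c\delta^b$. Conjugating a tridiagonal matrix by an exponential weight of rate $\omega$ changes its Hermitian part by $O(\omega^2)$; this is the band-edge Combes-Thomas estimate [19]. Therefore the box resolvents are $O(\delta^{-b})$, and

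$$
|u^0_m|\lesssim\delta^{-b}e^{-c\delta^{b/2}|m|},\qquad \|u^0\|_2\le\delta^{-2},\qquad \|u^0\|_1\le\delta^{-3}.
$$

The boxes have length at least $c/\delta$, and $b<2$. So the hoppings are smaller than every power of $\delta$.

Put $s_0=8/(2-a)$. For $|x|,|x'|\le\delta^{s_0}$ and $|E-E_k|,|E'-E_k|\le\delta^{s_0}$, the resolvent identity gives $\|u^0-u'^0\|_2\lesssim\delta^3$. Every other site of the two boxes is at distance at least $c\delta$ from the cusp. Thus (9) becomes

$$
\Phi_0(E,x)-\Phi_0(E',x')=v(x)-v(x')+O(\delta^{-6}|x-x'|)-\langle u^0,u'^0\rangle(E-E'), \tag{10}
$$

with $\frac12\le\langle u^0,u'^0\rangle\le\delta^{-4}$. On each side of $0$ the cusp dominates the error, because $|v'|\gtrsim\delta^{-8}$ there.

Lemma 3, applied with radius $|x|$, gives $\Phi_0(E_k,x)\gtrsim|x|^b$ throughout $U_0$. On the other hand, $\Phi_0(E_k,\cdot)$ cannot uniformly dominate the hoppings, since $E_k$ is in the spectrum. So it is smaller than every power of $\delta$ at some equally small $x$. By (10), the same is true of $\Phi_0(E_k,0)$.

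Now let $E\in[E_k+\eta,E_k+2\eta]$ with $\eta\asymp\delta^{3s_0}$. Every small $\eta$ arises from an admissible $\delta$. Using $\partial_E\Phi_0=-\|u^0\|_2^2$, we find

$$\Phi_0(E,0)\le-\eta/3,\qquad \Phi_0(E,x)\ge\delta^{2s_0}\quad\text{for }\delta^{s_0}\le|x|<\delta.$$

By (10), $\Phi_0(E,\cdot)$ has exactly two zeros $\theta_1^-<0<\theta_1^+$. They satisfy $\eta^{1/(a-1)}\lesssim|\theta_1^\pm|\ll\delta^{s_0}$. The slopes at the two zeros have opposite signs.

**Induction.** Put $\delta_0=\delta$ and $\delta_{n+1}=\delta_n^q$, where $q=\lceil40s_0/(a-1)\rceil$. For $n\ge1$, let $U_n$ consist of the two intervals $U_n^\pm$ of radius $\delta_n$ around points $\theta_n^\pm(E)$, which are constructed below. We retain only energies for which

$$
\|\theta_n^+-\theta_n^-+m\beta\|\ge2\delta_n,\qquad \|\theta_n^\pm+m\beta\|\ge2\delta_n\qquad(0<|m|\le\delta_n^{-1/4}). \tag{11}
$$

Visits to $U_n$ are then more than $\delta_n^{-1/4}$ apart and at most $r_n=C/\delta_n$ apart. In particular, each box of level $n$ contains at least $2q$ boxes of level $n-1$.

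The induction hypothesis at level $n$ has two parts:

- the hoppings are at most $\delta_{n+3}$;
- $|\Phi_n|\ge\delta_{n+1}/2$ on $U_n\setminus U_{n+1}$.

Both hold for $n=0$. Assume them at level $n$, and assume (11) at level $n+1$.

Inside a box of level $n+1$, the level-$n$ tridiagonal matrix is diagonally dominant. The amplitude of $u^{n+1}$ at the $i$th intermediate visit is therefore at most $\delta_{n+3}^{3i/4}$. It follows that

$$
\|u^{n+1}-u^n\|_1\le\delta_{n+3}^{1/2},\qquad |\Phi_{n+1}-\Phi_n|\le\delta_{n+3}, \tag{12}
$$

and that the new hoppings are at most $\delta_{n+3}^q=\delta_{n+4}$.

To verify the second part at a level $n\ge1$, let $E$ and $E'$ satisfy (11) up to that level. Take $x\in U_n^\pm(E)$ and $x'\in U_n^\pm(E')$, with the same sign. We split the sum (9) as follows.

- The sites $|m|\le r_0$ contribute as in (10).
- For $r_{i-1}<|m|\le r_i$, Eq. (12) gives $\sum|u_m|\le2\delta_{i+2}^{1/2}$. If $1\le i<n$, condition (11) keeps these sites at distance at least $\delta_{i+1}$ from the cusp. Their potential terms total $O(|x-x'|\delta_{i+2}/\delta_{i+1})$.
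- The last shell and the boundary terms contribute $O(\delta_{n+2})$.

Therefore

$$
\Phi_n(E,x)-\Phi_n(E',x')=\pm\varsigma\,(x-x')-\langle u,u'\rangle(E-E')+O(\delta_{n+2}), \tag{13}
$$

where $1\le\varsigma\le\delta_1^{-1/10}$ and $\frac13\le\langle u,u'\rangle\le2\delta^{-4}$.

Inductively, $\Phi_n(E,\theta_n^\pm)=O(\delta_{n+1})$. By (13), $\Phi_n$ changes sign within $O(\delta_{n+1})$ of $\theta_n^\pm$, and its jumps are $O(\delta_{n+2})$. Choose $\theta_{n+1}^\pm$ there with $\Phi_n(E,\theta_{n+1}^\pm)=O(\delta_{n+2})$. Then $U_{n+1}\subset U_n$, and (13) gives the second part of the hypothesis.

**Measure of the retained energies.** By (10) and (13), the quantities $\theta_n^+$ and $-\theta_n^-$ increase with $E$ at a rate of at least $\delta_1^{1/10}/3$, up to errors $O(\delta_{n+1})$. Each condition in (11) therefore excludes a set of diameter $O(\delta_1^{-1/10}\delta_n)$.

Remove open intervals that cover these sets. Their total length is at most

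$$C\delta_1^{-1/10}\sum_{n\ge1}\delta_n^{3/4}=o(\eta).$$

On the remaining compact set $\mathcal G$, put $\theta(E)=\lim\theta_n^+$ and $u(E)=\lim u^n(E,\theta(E))$. Then

$$
\mathcal H_{\theta(E)}u(E)=Eu(E),\qquad u_0=1,\qquad \sum_m\sup_{E\in\mathcal G}|u_m(E)|<\infty .
$$

The last bound follows from (12). By (13), the map $E\mapsto\theta(E)$ is bi-Lipschitz. The uniform tail bound and the simplicity of eigenvalues make $u(E)$ continuous.

### C. Return to real space

For $E\in\mathcal G$, the bounded function

$$\psi_n=e^{2\pi in\theta(E)}\sum_mu_m(E)\,e^{2\pi im(n\beta+\phi)}$$

solves $H_\phi\psi=E\psi$. This is the Bloch wave in part (ii).

Regard $u$ and $E$ as functions of $\theta\in\theta(\mathcal G)$. For $f\in L^2(\theta(\mathcal G))$, extended by zero, define

$$
(\mathcal Wf)(x)=\sum_me^{2\pi im\phi}\,(u_mf)(x-m\beta).
$$

The operator $\mathcal W$ is bounded. By (1), it intertwines multiplication by $E(\theta)$ with $H_\phi$, and hence it intertwines their spectral projections. Since $E(\theta)$ is bi-Lipschitz, the range of $\mathcal W$ lies in the absolutely continuous subspace of $H_\phi$.

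Given a subset of $\mathcal G$ of positive measure, let $f$ be the indicator of a positive-measure piece of its image. Choose this piece so short that its translates by $m\beta$, $|m|\le m_0$, are disjoint. For large $m_0$,

$$\|\mathcal Wf\|\ge\Big(1-\sum_{|m|>m_0}\sup|u_m|\Big)\|f\|>0.$$

So the subset carries absolutely continuous spectrum for every $\phi$.

Let $\mathcal G_k$ be the union of the sets $\mathcal G$ over small dyadic $\eta$. It has right density one at $E_k$. This proves part (ii). ∎

## V. Conclusions

For $1<a<2$, any nonzero RSO coupling produces infinitely many alternations of localized and extended states at every sufficiently large $W$. In this regime the single-edge windows reported in Ref. [6] cannot exist in the infinite chain.

The extended states constructed here begin at the gap labels $1-2\{k\beta\}$. For the golden mean, the fractions $\beta^s\pm\beta^m$ of Ref. [6] belong to the same group $\mathbb Z+\beta\mathbb Z$. They cannot list all these labels, because their closure is countable, whereas the labels found here accumulate on a set of measure $1-O(\gamma)$.

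The mechanism requires spin-orbit coupling. At $\lambda=0$ every step of Sec. III preserves reflection symmetry, so $w_*=0$ and the cusp sits at a node. We make no claim about the number of edges in that case.

We have not shown that the spectrum immediately above $E_k$ is purely absolutely continuous. The threshold in $W$ is not explicit, and the multifractal regime $a\le1$ is not treated.

## Appendix: Proof of Lemma 1

Take all norms at scale $K=K_{j+1}$, and let $N=N_j$. Convolution of Fourier coefficients gives

$$
|FY|,\ |YF|\le|F|\,\|Y\|,\qquad \|YY'\|\le\|Y\|\,\|Y'\|,\qquad |FF'|\lesssim K|F|\,|F'|. \tag{A1}
$$

Write the matrix (3) as $T=A^{1/2}e^{\mathcal F}A^{1/2}$, so that $|\mathcal F|\lesssim\mathfrak s$. For a traceless $Y$ with modes $0<|n|\le N$, put

$$
Y_1=A^{-1/2}Y(\cdot+\beta)A^{1/2},\qquad Y_2=A^{1/2}YA^{-1/2},\qquad X=Y_1-Y_2 .
$$

In case (a), the map $Y\mapsto X$ has divisors comparable to $\|n\beta\|$ and $\|n\beta\pm2\rho'\|$. In case (b), its inverse on mode $n$ is $O(1/\|n\beta\|)$, because $|M|\ll1/N$.

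The points $n\beta$ with $|n|\le N$ are $c/N$-separated. So in both cases the inverse divisors have sum $O(N^\tau+N\log N)$, and

$$\|Y\|\lesssim K_{j+2}|X|.$$

Measuring $X$ by its largest Fourier coefficient and $Y$ by their sum loses only about one power of $K$. This is why the iteration works for every $a>1$.

Conjugation by $e^Y$ replaces $\mathcal F$ by

$$\log(e^{-Y_2-X}e^{\mathcal F}e^{Y_2})=\mathcal F-X+\mathcal Q.$$

The series $\mathcal Q$ starts at second order and vanishes when $\mathcal F=X=0$. Each of its monomials therefore contains $\mathcal F$ or $X$. By (A1), on the ball $|\mathcal F|,|X|\lesssim\mathfrak s$, it has norm $O(\kappa\mathfrak s)$ and Lipschitz constant $O(\kappa)$ in $(\mathcal F,X)$.

Let $\mathcal P$ project onto the modes $0<|n|\le N$. The equation $X=\mathcal P(\mathcal F+\mathcal Q)$ has a unique solution in this ball, by contraction. The solution is Lipschitz in $\mathcal F$ and continuous in $A$.

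The new logarithm consists of a constant $\mathsf c=\hat{\mathcal F}(0)+O(\kappa\mathfrak s)$ and modes $|n|>N$ of norm $O(\mathfrak s)$. At scale $K_{j+2}\ge N$, these modes gain a factor $(2K/N)^p\lesssim K^{-60}$. Taking $A'=A^{1/2}e^{\mathsf c}A^{1/2}$ gives the bounds on $Y$, $A'-A$ and $\mathcal R'$.

For the asymmetric parts, consider $T^*(x)=ST(-x-\beta)^{-1}S$. Since $SA^{-1}S=A$, it has the form (3), with $F^*$ in place of $F$ and a remainder of comparable norm. Its logarithm differs from $\mathcal F$ by $O(\mathfrak s^-)$.

By uniqueness, the outputs for $T^*$ are $Y^*$ and $SA'^{-1}S$. The latter is $A'$ with its diagonal entries exchanged. The Lipschitz bounds now give the estimates for $Y^-$ and $A'_{11}-A'_{22}$.

In case (b), first set $\mathcal R=0$. The map $F\mapsto\log A'-M-\hat F(0)$ vanishes at $F=0$, commutes with $*$, and has Lipschitz constant $O(\kappa+|M|)$. Comparing $F$ with $0$ and with $F^*$ gives the last two estimates. Restoring $\mathcal R$ adds $O(|\mathcal R|)$. ∎
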